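\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\bG}{\bm{G}}
\newcommand{\bH}{\bm{H}}
\newcommand{\bS}{\bm{S}}
\newcommand{\bs}{\bm{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\girth}{\mathrm{girth}}
\newcommand{\dist}{\mathrm{dist}}

\title{Spectral Planting and the Girth and Diameter of\\ Ramanujan Graphs of Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Ramanujan graphs of logarithmic girth exist in every degree $d\ge3$. The known families with both properties are arithmetic and require $d-1$ to be a prime power. For every $d$ we obtain bipartite Ramanujan graphs on $N$ vertices with girth at least $(1-o(1))\log_{d-1}N$. We also obtain non-bipartite ones, of every large admissible order, with girth greater than $\frac13\log_{d-1}N$. Finally, we show that the bound $2\log_{d-1}N+O(1)$ of Lubotzky, Phillips and Sarnak on the diameter of a Ramanujan graph is attained in every degree, up to an additive constant.

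The diameter proof adapts \emph{spectral planting}, a technique from average-case complexity for inserting structure into a graph without pushing an eigenvalue out of the bulk. In all, we use three plantings: negative cycles in a random signing, short cycles at random locations in a graph of large girth, and an equitable partition with exponentially unequal cells. These are combined with interlacing families and with the edge universality theorem of Huang, McKenzie and Yau.
\end{abstract}

\section{Introduction}

A finite $d$-regular graph can imitate the infinite $d$-regular tree in two ways. It can have no short cycles, so that it agrees with the tree on large balls. It can also have all of its nontrivial adjacency eigenvalues in $[-2\sqrt{d-1},2\sqrt{d-1}]$, the spectrum of the tree, in which case it is called \emph{Ramanujan}. Each kind of imitation has a limit: the Moore bound restricts the girth of an $N$-vertex graph to $2\log_{d-1}N+O(1)$, and by the Alon--Boppana bound no smaller symmetric interval is possible for an infinite family. Lubotzky, Phillips and Sarnak~\cite{LPS} and Margulis~\cite{Mar} showed in 1988 that, when $d-1$ is an odd prime, a single family can be Ramanujan and have logarithmic girth. Morgenstern~\cite{Mor} extended this to prime powers. This paper treats all the remaining degrees, of which the first is $d=7$.

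\paragraph{Girth of Ramanujan graphs.}
Each of the two properties is known separately in every degree. Erd\H{o}s and Sachs~\cite{ES} constructed $d$-regular graphs of girth $(1-o(1))\log_{d-1}N$; see~\cite{LS} for a randomized construction. Marcus, Spielman and Srivastava~\cite{MSS1} produced bipartite Ramanujan graphs of every degree, and Huang, McKenzie and Yau~\cite{HMY} proved that about $69\%$ of all large $d$-regular graphs are Ramanujan.

Neither of these existence theorems gives large girth. The first builds a tower of lifts, and guarantees only the girth of the graph at the bottom. The second concerns typical graphs, whereas girth $c\log_{d-1}N$ is an event of probability $\exp(-N^{c+o(1)})$ for small $c>0$~\cite{MWW}. Ramanujan graphs do have few short cycles per vertex~\cite{AGV}, but they may have some.

The closest earlier result is due to Paredes~\cite{Par}, who built on~\cite{MOP,AGS}. He removed the short cycles of a random regular graph and obtained, for every $d$ and $\eps>0$, girth $\Omega(\log_{d-1}N)$ with eigenvalue bound $2\sqrt{d-1}+\eps$. When $d-1$ is not a prime power, we know of no earlier family of exactly Ramanujan graphs whose girth tends to infinity at any rate. The difficulty is that there is almost no room for error. A random Ramanujan graph clears the threshold by only about $N^{-2/3}$, and interlacing arguments come with no margin that one can spend.

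\paragraph{Spectral planting.}
Our starting point for the diameter is an idea of Bandeira, Banks, Kunisky, Moore and Wein~\cite{BBKMW}. They wished to hide a coloring in a random regular graph. The usual way of doing so couples the coloring to the surrounding randomness and produces an outlying eigenvalue, which they call \emph{pushout}. They avoid it by making the color classes an equitable partition. The planted structure then spans an invariant subspace, and the rest of the spectrum is undisturbed.

In~\cite{BBKMW} the purpose is to show that the spectrum cannot reveal a coloring. We use the same principle to prove an existence theorem: if a structure can be planted without pushout, then some Ramanujan graph contains it. No theorem of~\cite{BBKMW} enters our proofs, but this principle guides the diameter construction. The two girth constructions resemble it in that they also avoid pushout.

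\paragraph{Planting negative cycles.}
A signing $s$ of the edges of a graph $G$ determines a $2$-lift of $G$. The fibers of the lift form an equitable partition, so its spectrum consists of that of $G$ together with that of the signed adjacency matrix $A_s$. A cycle whose signs multiply to $-1$ lifts to a cycle of twice the length. We therefore plant the product $-1$ on a family of vertex-disjoint short cycles and leave all other signs random. We show that some such signing has no eigenvalue above $2\sqrt{d-1}$.

Only disjoint cycles can be treated in one step, and each step doubles the number of vertices. So we begin with a random Ramanujan graph, whose cycles of length up to $(1-\eps)\log_{d-1}N$ overlap very little. Then $O(\log\log N)$ steps remove them all.

\paragraph{Why is this planting quiet?}
For a uniformly random signing, the expected characteristic polynomial of $A_s$ is the matching polynomial $m_G$~\cite{GG}, whose roots are at most $2\sqrt{d-1}$. If we prescribe the sign $s(C)$ of a single cycle $C$, it becomes
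\[
m_G(z)-2\,s(C)\,m_{G-C}(z).
\]
Both matching polynomials are positive for $z>2\sqrt{d-1}$. A positive cycle lowers the sum there and may push a root out. A negative cycle only raises it. Thus the sign needed to lengthen a cycle is also the sign that cannot cause pushout.

\paragraph{The non-bipartite case.}
Interlacing controls one end of the spectrum, which suffices only for bipartite graphs. To control both ends we plant in the opposite direction. We take a uniformly random graph $\bH$ of large girth and plant short cycles in it at random, at the rate at which they occur in a uniformly random graph $\bG$. The outcome can be coupled to equal $\bG$ with high probability.

The planting locations are chosen without looking at the eigenvectors of $\bH$. Hence each planted cycle changes the Rayleigh quotient of an extreme eigenvector by $O(1/N)$ on average, however localized that eigenvector may be. If there are $o(N^{1/3})$ short cycles, the total change is smaller than the margin of $\bG$. So $\bH$ inherits the Ramanujan property from $\bG$.

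\paragraph{Planting two distant vertices.}
The eigenvalue bound forces a Ramanujan graph to have diameter at most $2\log_{d-1}N+O(1)$~\cite{LPS}, while typical distances are $(1+o(1))\log_{d-1}N$~\cite{LP,Sar}. Sardari~\cite{Sar} showed that some of the arithmetic graphs have diameter at least $\frac43\log_{d-1}N-O(1)$, and we know of no larger constant in the literature. We show that the largest possible constant is $2$. Here the planted structure is an equitable partition, as in~\cite{BBKMW}, but with cells that range in size from one vertex to a constant fraction of the graph.

\subsection{Earlier Ideas Used in the Proofs}

The study of $2$-lifts through signings goes back to Bilu and Linial~\cite{BL}. Interlacing families are due to Marcus, Spielman and Srivastava~\cite{MSS1,MSS2}, and were extended to lifts of all orders by Hall, Puder and Sawin~\cite{HPS}. Mohanty and O'Donnell~\cite{MO} also use interlacing families in which some cycles survive the averaging. Our addition is to prescribe the signs of those cycles so that their contribution is favorable.

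The local move that creates or destroys a cycle is a standard switching, of the kind used in~\cite{MWW} to count graphs by their short cycles. Modifying a random graph to remove those cycles is the approach of~\cite{Par}. Our addition is to analyze the move in the direction that creates cycles. The graphs of large diameter consist of two trees joined at their leaves, a shape familiar from~\cite{CCD}. Gluing trees while controlling the spectrum appears in~\cite{AGS}, with a loss in the eigenvalue bound.

\subsection{Notation}

The degree $d\ge3$ is fixed, and we abbreviate
\[
q=d-1,\qquad \rho=2\sqrt{q}.
\]
Graphs are finite and simple unless we say otherwise. The adjacency matrix of an $n$-vertex graph $G$ is $A_G$, its eigenvalues are $\lambda_1\ge\dots\ge\lambda_n$, and $\lambda(G)=\max\{\lambda_2,-\lambda_n\}$. The \emph{excess} of $G$ is $|E(G)|-|V(G)|$. We write $e_v$ for the standard basis vector of a vertex $v$.

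Random objects are set in boldface, and $\sG_{n,d}$ is the uniform distribution on $d$-regular graphs with vertex set $\{1,\dots,n\}$. Asymptotic statements refer to $n\to\infty$ with $dn$ even, and ``w.h.p.''\ means with probability $1-o(1)$. Implied constants may depend on $d$ and on other parameters declared fixed.

\section{Main Results}

\subsection{Setup and Definitions}

\begin{definition}
A $d$-regular graph $G$ is a \emph{non-bipartite Ramanujan graph} if $\lambda(G)\le\rho$. It is a \emph{bipartite Ramanujan graph} if it is bipartite and $\lambda_2\le\rho$.
\end{definition}

\noindent Since $\rho<d$, graphs of both kinds are connected. The spectrum of a bipartite graph is symmetric about zero, so in both cases every eigenvalue other than $\pm d$ lies in $[-\rho,\rho]$.

\begin{definition}
An \emph{$r$-lift} of $G$ is a graph obtained by replacing each vertex with a fiber of $r$ vertices, and each edge with a perfect matching between the two fibers. The functions that sum to zero on every fiber form an invariant subspace of its adjacency matrix. The eigenvalues on this subspace are the \emph{new eigenvalues}; the others are those of $G$.
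\end{definition}

\noindent A \emph{signing} is a map $s:E(G)\to\{\pm1\}$, and $A_s$ is $A_G$ with its entries signed accordingly. It defines a $2$-lift, in which negative edges are replaced by the crossed matching. The new eigenvalues of this lift are the eigenvalues of $A_s$~\cite{BL}. The sign $s(C)$ of a cycle is the product of the signs of its edges, and the preimage of a negative cycle is a single cycle of twice the length.

For connected $G$, let $\rho(G)$ be the spectral radius of its universal covering tree. It is the same for all connected lifts of $G$, and it is at most $\rho$ if $G$ has maximum degree at most $d$.

\subsection{Girth}

Our main result reaches the Erd\H{o}s--Sachs bound in every degree with no loss in the spectrum.

\begin{theorem}[Bipartite graphs]\label{thm:bip}
Fix $d\ge3$ and $\eps\in(0,1)$. There is a constant $C$ such that, for all large $n$ with $dn$ even, some $d$-regular bipartite Ramanujan graph has between $2n$ and $n(\log n)^C$ vertices and girth greater than $(1-\eps)\log_{d-1}n$.

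Consequently there is a sequence of $d$-regular bipartite Ramanujan graphs, with $N\to\infty$ vertices, whose girth is at least $(1-o(1))\log_{d-1}N$.
\end{theorem}

\noindent With a smaller constant we obtain non-bipartite graphs of every size. In fact, most graphs of the required girth will do.

\begin{theorem}[Non-bipartite graphs]\label{thm:nonbip}
Fix $d\ge3$, and let $g=g(n)$ be an integer with $3\le g\le\frac13\log_{d-1}n$. Let $\bH$ be uniformly distributed over the $d$-regular graphs on $n$ labeled vertices with girth greater than $g$. Then
\[
\liminf_{n\to\infty}\ \Pr\bigl[\lambda(\bH)\le2\sqrt{d-1}\,\bigr]>0.66 .
\]
In particular, for all large $n$ with $dn$ even, there is a $d$-regular non-bipartite Ramanujan graph on $n$ vertices with girth greater than $\frac13\log_{d-1}n$.
\end{theorem}

\noindent If the number of vertices is unrestricted, then neither regularity nor any result on random graphs is needed.

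\begin{theorem}[Lifts of arbitrary graphs]\label{thm:lifts}
Let $G$ be a connected graph and let $g\ge3$. Then $G$ has a connected lift of girth greater than $g$ whose new eigenvalues are all at most $\rho(G)$.
\end{theorem}

\noindent For example, taking $G=K_{a,b}$ with $a,b\ge2$ gives $(a,b)$-biregular graphs of arbitrarily large girth with $\lambda_2\le\sqrt{a-1}+\sqrt{b-1}$. Theorems~\ref{thm:lifts}, \ref{thm:bip} and~\ref{thm:nonbip} are proved in Sections~\ref{sec:negative}, \ref{sec:bip} and~\ref{sec:nonbip}, respectively.

\subsubsection{Discussion of the Constants}

The constant $1$ in Theorem~\ref{thm:bip} is the point beyond which a typical vertex of a random regular graph lies on polynomially many short cycles. Treating disjoint families one at a time then becomes too expensive. The constant $\frac13$ in Theorem~\ref{thm:nonbip} comes from comparing $q^g/n$ with $n^{-2/3}$. We do not claim that either constant is optimal. Where arithmetic constructions exist they do better, reaching $\frac43$ in the bipartite case~\cite{LPS,Mor}. Our results are existence theorems, and we do not give a deterministic polynomial-time construction.

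\subsection{Diameter}

\begin{theorem}\label{thm:diam}
For every $d\ge3$ there are $d$-regular bipartite Ramanujan graphs, with arbitrarily large number of vertices $N$, whose diameter is at least
\[
2\log_{d-1}N-5 .
\]
\end{theorem}

\noindent Thus the upper bound of~\cite{LPS} is sharp up to an additive constant. Any improvement of its leading constant for the arithmetic graphs must use more than their being Ramanujan. The proof is in Section~\ref{sec:diam}.

\section{Preliminaries}

We state here the results that we use without proof. The \emph{matching polynomial} of an $n$-vertex graph $G$ is
\[
m_G(z)=\sum_{M}(-1)^{|M|}z^{n-2|M|},
\]
where $M$ ranges over the matchings of $G$. For the graph with no vertices it equals $1$.

\begin{theorem}[\cite{HL,God}; see {\cite[Section 3]{MSS1}}]\label{thm:HL}
If $G$ is connected and $G'$ is an induced subgraph of $G$, then all roots of $m_{G'}$ are real and lie in $[-\rho(G),\rho(G)]$.
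\end{theorem}

\begin{theorem}[{\cite[Section 4]{MSS2}}]\label{thm:MSS}
Let $\bm r_1,\dots,\bm r_k$ be independent, finitely supported random vectors in $\RR^n$, and let $\bm B=\sum_i\bm r_i\bm r_i^\top$. Then $\EE\det(zI-\bm B)$ is real-rooted. With positive probability, the largest eigenvalue of $\bm B$ is at most the largest root of this polynomial.
\end{theorem}

\begin{theorem}[\cite{HPS}]\label{thm:HPS}
For every $r\ge2$, every connected graph $G$ has an $r$-lift whose new eigenvalues are all at most $\rho(G)$.
\end{theorem}

The next two results concern $\bG\sim\sG_{n,d}$. Let $F_1$ be the distribution function of the Tracy--Widom law of the Gaussian orthogonal ensemble. It is continuous, and $F_1(0)=0.8319\ldots$

\begin{theorem}[\cite{HMY}]\label{thm:HMY}
Fix $d\ge3$. There is $c_d>0$ such that each of $c_dn^{2/3}(\lambda_2(\bG)-\rho)$ and $c_dn^{2/3}(-\lambda_n(\bG)-\rho)$ converges in distribution to the law with distribution function $F_1$.
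\end{theorem}

\noindent By a union bound, for every fixed $\delta\ge0$,
\begin{equation}\label{eq:edge}
\Pr\bigl[\lambda(\bG)\le\rho-\delta n^{-2/3}\bigr]\ \ge\ 2F_1(-c_d\delta)-1-o(1).
\end{equation}

\begin{theorem}[\cite{MWW}]\label{thm:MWW}
If $g=g(n)\ge3$ and $q^{2g-1}=o(n)$, then
\[
\Pr[\girth(\bG)>g]=(1+o(1))\,e^{-\mu},\qquad\text{where}\quad \mu=\sum_{\ell=3}^g\frac{q^\ell}{2\ell}.
\]
\end{theorem}

We also need two routine first-moment estimates, which we prove for completeness.

\begin{lemma}\label{lem:sparse}
Let $\bG\sim\sG_{n,d}$, let $j\ge1$ be fixed, and let $3\le k=O(\log n)$.
\begin{enumerate}
\item[(a)] The probability that $\bG$ has a connected subgraph with at most $k$ edges and excess at least $j$ is $O(k^{3j+1}q^kn^{-j})$.
\item[(b)] The expected number of cycles of length $k$ in $\bG$ is $O(q^k/k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the configuration model, a uniformly random pairing of $dn$ half-edges. It gives a simple graph with probability bounded away from zero, and conditioned on this event its law is $\sG_{n,d}$~\cite{Bol}.

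Let $F$ be a graph with $h\le k$ edges, excess $i\ge0$ and no isolated vertices. There are at most $n^{h-i}$ ways to place its vertices. The number of ways to assign half-edges is at most $\prod_v dq^{\deg_F(v)-1}=d^{h-i}q^{h+i}$. A given set of $h$ disjoint pairs appears with probability at most $(dn-2h)^{-h}=(1+o(1))(dn)^{-h}$. So for bounded $i$, the expected number of labeled copies of $F$ is $O(q^hn^{-i})$. A $k$-cycle has excess zero and $2k$ automorphisms, which proves (b).

For (a), take a connected subgraph of excess at least $j$. Delete edges that lie on cycles until the excess is $j$, and then delete leaves repeatedly. This leaves a connected graph of excess $j$ and minimum degree at least $2$. Suppressing its vertices of degree $2$ gives a multigraph of excess $j$ and minimum degree at least $3$, which has at most $3j$ edges. Hence for each $h\le k$ there are $O(k^{3j})$ possible isomorphism types. Summing the preceding bound over types and over $h$ proves (a).
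\end{proof}

\section{Planting Negative Cycles}\label{sec:negative}

\subsection{A Single L\mbox{}ift}

\begin{proposition}\label{prop:negative}
Let $G$ be a connected graph and let $\sC$ be a family of pairwise vertex-disjoint cycles in $G$. There is a signing $s$ such that every cycle of $\sC$ is negative and every eigenvalue of $A_s$ is at most $\rho(G)$.
\end{proposition}

\begin{proof}
Define a random signing $\bs$ as follows. On each cycle of $\sC$, give one fixed edge the sign $-1$ and the other edges the sign $+1$. Give all remaining edges of $G$, including any chords of these cycles, independent uniform signs.

We first compute $p(z)=\EE\det(zI-A_{\bs})$. Call a subgraph $F$ \emph{elementary} if each of its components is a single edge or a cycle, and let $a(F)$ be the number of single-edge components. Grouping the terms of the determinant by their cycle structure gives
\[
\det(zI-A_{s})=\sum_{F\text{ elementary}}z^{|V(G)|-|V(F)|}\,(-1)^{a(F)}\prod_{\text{cycles }C\text{ of }F}\bigl(-2s(C)\bigr).
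\]
If some cycle of $F$ contains a randomly signed edge, the term of $F$ has mean zero. The members of $\sC$ are vertex-disjoint, so they are the only cycles without such an edge, and each of them contributes a factor $+2$. Therefore
\begin{equation}\label{eq:expected}
p(z)=\sum_{\mathcal{D}\subseteq\sC}2^{|\mathcal{D}|}\;m_{G-V(\mathcal{D})}(z),
\end{equation}
where $G-V(\mathcal{D})$ is obtained by deleting the vertices of the cycles in $\mathcal{D}$. Matching polynomials are monic, so by Theorem~\ref{thm:HL} every summand is positive for $z>\rho(G)$. Hence $p$ has no root greater than $\rho(G)$.

Now let $D$ be the maximum degree of $G$, and write
\[
A_{\bs}+DI=\sum_{uv\in E(G)}(e_u+\bs_{uv}e_v)(e_u+\bs_{uv}e_v)^\top+\sum_{v}(D-\deg v)\,e_ve_v^\top .
\]
The right side is a sum of outer products of independent random vectors, some of which are deterministic. Its expected characteristic polynomial is $p(z-D)$. By Theorem~\ref{thm:MSS}, some outcome $s$ has all eigenvalues of $A_s+DI$ at most $\rho(G)+D$.
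\end{proof}

\subsection{A Tower of Lifts}

The preimage of a cycle $C$ in any lift is a disjoint union of cycles, whose lengths are multiples of $|C|$.

\begin{lemma}\label{lem:tower}
Let $G$ be connected and let $t\ge1$. Let $\sC_1,\dots,\sC_c$ be nonempty families of cycles in $G$, where the cycles within each family are pairwise vertex-disjoint. Then $G$ has a connected $2^{ct}$-lift such that
\begin{enumerate}
\item[(i)] all new eigenvalues are at most $\rho(G)$, and
\item[(ii)] for each $C\in\sC_1\cup\dots\cup\sC_c$, every component of the preimage of $C$ has length at least $2^t|C|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We perform $t$ rounds for each $i=1,\dots,c$. In a round for $i$, consider the components of the preimages of the cycles of $\sC_i$ in the current graph. They are vertex-disjoint cycles. Apply Proposition~\ref{prop:negative} to them and pass to the resulting $2$-lift.

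This lift is connected, because the current graph is connected and has a negative cycle. Its universal cover is therefore still that of $G$, and every round adds only eigenvalues at most $\rho(G)$. A round for $i$ doubles the length of every component above a cycle of $\sC_i$, and no round produces a component shorter than the one it covers.
\end{proof}

A cycle in a lift of $G$ projects to a closed walk in $G$ of the same length. This walk is \emph{cyclically non-backtracking}: no step reverses the preceding one, with the last step regarded as preceding the first.

\begin{proof}[Proof of Theorem~\ref{thm:lifts}]
If $G$ is a tree there is nothing to prove. Otherwise it suffices to increase the girth $h$ of $G$, since we may then repeat the step. Apply Lemma~\ref{lem:tower} with $t=1$, putting each $h$-cycle of $G$ in a family by itself. A cycle of length at most $h$ in the lift would project to a cyclically non-backtracking closed walk of length at most $h$, which must go once around an $h$-cycle. This is excluded by (ii).
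\end{proof}

\section{Bipartite Ramanujan Graphs of Large Girth}\label{sec:bip}

In this section we fix $\eps\in(0,1)$ and set
\[
g=\lfloor(1-\eps)\log_qn\rfloor,\qquad j=\lceil2/\eps\rceil .
\]
A cycle is \emph{short} if its length is at most $g$.

\begin{lemma}\label{lem:base}
For all large $n$ with $dn$ even, there is a $d$-regular non-bipartite Ramanujan graph $G$ on $n$ vertices with the following properties.
\begin{enumerate}
\item[(i)] Every cyclically non-backtracking closed walk of length at most $g$ is supported on a single short cycle.
\item[(ii)] The short cycles can be partitioned into at most $2^j$ families, each consisting of pairwise vertex-disjoint cycles.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $q^g/n\le n^{-\eps}$ and $q^{(j+1)g}n^{-j}\le n^{1-\eps(j+1)}\le n^{-1}$. So by Lemma~\ref{lem:sparse}(a), w.h.p.\ the graph $\bG\sim\sG_{n,d}$ has
\begin{enumerate}
\item[(A)] no connected subgraph with at most $g$ edges and positive excess, and
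\item[(B)] no connected subgraph with at most $(j+1)g$ edges and excess at least $j$.
\end{enumerate}
By~\eqref{eq:edge} with $\delta=0$, it is Ramanujan with probability bounded away from zero. Let $G$ be a non-bipartite Ramanujan graph satisfying (A) and (B).

The edges of a walk as in (i) form a connected subgraph with at most $g$ edges and minimum degree at least $2$. By (A) its excess is zero, so it is a short cycle.

For (ii), join two short cycles if they share a vertex, and call the resulting connected components \emph{clusters}. List the cycles of a cluster so that each one after the first meets an earlier one, and discard each cycle contained in the union of the earlier ones. Each remaining cycle after the first adds one or more paths whose endpoints, possibly equal, lie in the current union. It therefore raises the excess by at least one.

If $j+1$ cycles remained, the union of the first $j+1$ would violate (B). So the union of the cluster has at most $jg$ edges, and by (B) its excess is less than $j$. Its cycle space over $\mathbb{F}_2$ has dimension at most $j$, so the cluster has at most $2^j$ members. Number the members of each cluster with distinct elements of $\{1,\dots,2^j\}$. Cycles with the same number lie in different clusters and are vertex-disjoint.
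\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
Take $G$ from Lemma~\ref{lem:base}, and let $B$ be its $2$-lift with all signs negative. The graph $B$ is bipartite, and its eigenvalues are those of $A_G$ and $-A_G$. Hence $B$ is a bipartite Ramanujan graph.

Partition the short cycles of $G$ into $c\le2^j$ nonempty families as in Lemma~\ref{lem:base}(ii). The components of their preimages give $c$ families of vertex-disjoint cycles in $B$. Apply Lemma~\ref{lem:tower} to these families with $t=\lceil\log_2g\rceil$, and call the resulting lift $L$. (If $c=0$, put $L=B$.) Then $L$ is $d$-regular and bipartite with $\lambda_2(L)\le\rho$, so it is Ramanujan. Its number of vertices is
\[
N=2n\cdot2^{ct}\le2n\,(2g)^{2^j}\le n(\log n)^C
\]
for a constant $C=C(d,\eps)$.

Suppose that $L$ has a cycle of length at most $g$. By Lemma~\ref{lem:base}(i), its projection to $G$ is supported on a short cycle. It is then a component of the preimage of that cycle, and so has length at least $3\cdot2^t>g$, a contradiction. Thus $\girth(L)\ge g+1>(1-\eps)\log_qn$.

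Finally, $\log N=(1+o(1))\log n$ for each fixed $\eps$. Letting $\eps$ tend to zero sufficiently slowly gives the last assertion.
\end{proof}

\section{Quietly Planting Short Cycles}\label{sec:nonbip}

We now prove Theorem~\ref{thm:nonbip}. In this section $3\le g\le\frac13\log_qn$, and a cycle is again \emph{short} if its length is at most $g$. The quantity $\mu$ of Theorem~\ref{thm:MWW} is increasing in $g$ and is $O(q^g/g)$, so
\begin{equation}\label{eq:mu}
q^g\le n^{1/3},\qquad \mu=O\bigl(n^{1/3}/\log n\bigr).
\end{equation}
In particular Theorem~\ref{thm:MWW} applies, and graphs of girth greater than $g$ exist for large $n$.

\subsection{The Planted Model}

\begin{definition}
Let $H$ be $d$-regular and let $3\le\ell\le g$. An \emph{$\ell$-site} of $H$ is a directed non-backtracking walk $\sigma=(u,x_1,\dots,x_\ell,w)$. Writing $E_{ab}=e_ae_b^\top+e_be_a^\top$, we put
\[
\Delta_\sigma=E_{x_1x_\ell}+E_{uw}-E_{ux_1}-E_{x_\ell w}.
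\]
\end{definition}

\noindent Adding $\Delta_\sigma$ to $A_H$ removes the first and last edges of the walk, closes $x_1,\dots,x_\ell$ into a cycle, and joins $u$ to $w$. There are exactly $dnq^\ell$ $\ell$-sites.

\begin{definition}[Planted model]
Draw $\bH$ uniformly from the $d$-regular graphs on $n$ vertices with girth greater than $g$. Given $\bH$, let $\bS$ be a random multiset of its sites, where the multiplicities are independent and that of an $\ell$-site is Poisson with mean $1/(2\ell dn)$. Put $\bm\Delta=\sum_{\sigma\in\bS}\Delta_\sigma$.
\end{definition}

\noindent The expected number of $\ell$-sites in $\bS$ is $q^\ell/(2\ell)$, and the expected size of $\bS$ is $\mu$.

\subsection{Coupling with the Uniform Model}

\begin{proposition}\label{prop:coupling}
There is a coupling of $\bG\sim\sG_{n,d}$ with $(\bH,\bS)$ such that $A_{\bG}=A_{\bH}+\bm\Delta$ w.h.p.
\end{proposition}

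\begin{proof}
We define a procedure that removes the short cycles of $\bG$, and compare the law of its output with the planted model.

\medskip\noindent\emph{The procedure.} Let $C_1,\dots,C_K$ be the short cycles of $\bG$, with lengths $\ell_1,\dots,\ell_K$. Independently for each $i$, choose uniformly one of the $2\ell_i$ ways to list the vertices of $C_i$ in cyclic order, say $x_i,\dots,y_i$. Also choose uniformly one of the $dn$ directed edges $(u_i,w_i)$ of $\bG$. Call the $2K$ edges $x_iy_i$ and $u_iw_i$ \emph{marked}. The procedure \emph{succeeds} if
\begin{enumerate}
\item[(S1)] the cycles $C_1,\dots,C_K$ are pairwise vertex-disjoint, and
\item[(S2)] each edge $u_iw_i$ is at distance at least $g$ from the other $2K-1$ marked edges.
\end{enumerate}
In that case, let $H$ be obtained from $\bG$ by deleting the marked edges and adding the \emph{new} edges $u_ix_i$ and $y_iw_i$ for all $i$. The output is $(H,S)$, where $S$ is the set of walks $(u_i,x_i,\dots,y_i,w_i)$.

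\medskip\noindent\emph{It succeeds w.h.p.} Two distinct short cycles that meet form a connected subgraph with at most $2g$ edges and positive excess. By Lemma~\ref{lem:sparse}(a) and~\eqref{eq:mu}, (S1) fails with probability $O(g^4q^{2g}/n)=o(1)$. By Lemma~\ref{lem:sparse}(b) we have $\EE K=O(\mu)$, so $K\le n^{1/3}/\sqrt{\log n}$ w.h.p. There are $O(q^g)$ edges within distance $g$ of any given edge. Given a graph satisfying this bound on $K$, condition (S2) therefore fails with probability $O(K^2q^g/n)=O(1/\log n)$.

\medskip\noindent\emph{Its output has girth greater than $g$.} Assume success. The $4K$ endpoints of the marked edges are distinct, and each lies on exactly one new edge. By (S2), no new edge was already present. So $H$ is simple and $d$-regular. Every vertex of $C_i$ is within distance $g/2$ of $x_i$, so by (S2) no edge $u_kw_k$ meets a short cycle of $\bG$. It follows that the walks in $S$ are sites of $H$, and
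\begin{equation}\label{eq:recover}
A_{\bG}=A_H+\sum_{\sigma\in S}\Delta_\sigma .
\end{equation}

Suppose that $H$ has a short cycle. Every short cycle of $\bG$ has lost an edge, so this cycle uses a new edge. That edge has an endpoint in some $\{u_i,w_i\}$, which by symmetry we take to be $u_i$. Follow the cycle from $u_i$, away from this new edge, and stop just before the next traversal of a new edge. This gives a path of fewer than $g$ unmarked edges of $\bG$, from $u_i$ to another vertex that is an endpoint of a marked edge. By (S2), that vertex is $w_i$. The path and the edge $u_iw_i$ then form a short cycle of $\bG$, which we have excluded. Hence $\girth(H)>g$.

\medskip\noindent\emph{The law of its output.} Let $Z$ be the number of $d$-regular graphs on $n$ labeled vertices, and let $Z_g$ be the number with girth greater than $g$. Fix a possible output $(H,S)$, whose sites have parameters $\ell_1,\dots,\ell_K$. It determines $\bG$ by~\eqref{eq:recover}, and the directed walks in $S$ determine all the choices that were made. Its probabilities under the procedure and under the planted model are therefore, respectively,
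\[
\frac1Z\prod_{i=1}^K\frac1{2\ell_idn}
\qquad\text{and}\qquad
\frac{e^{-\mu}}{Z_g}\prod_{i=1}^K\frac1{2\ell_idn}.
\]
Their ratio is $e^\mu Z_g/Z$. It does not depend on $(H,S)$, and it is $1+o(1)$ by Theorem~\ref{thm:MWW}. Since the procedure succeeds w.h.p., the two laws are at total variation distance $o(1)$. We may thus couple the output to equal $(\bH,\bS)$ w.h.p., and~\eqref{eq:recover} completes the proof.
\end{proof}

\subsection{The Effect on the Spectrum}

\begin{lemma}\label{lem:quiet}
Let $\bm v\in\RR^n$ be a unit vector that is a function of $\bH$. Then $\EE|\bm v^\top\bm\Delta\bm v|\le8\mu/n$.
\end{lemma}

\begin{proof}
Condition on $\bH$, so that $\bm v=v$ is fixed. For a site $\sigma=(u,x_1,\dots,x_\ell,w)$, the inequality $2|ab|\le a^2+b^2$ gives
\[
|v^\top\Delta_\sigma v|\le2\bigl(v_u^2+v_{x_1}^2+v_{x_\ell}^2+v_w^2\bigr).
\]
In a $d$-regular graph, exactly $dq^\ell$ of the $\ell$-sites have a given vertex in a given position. So the average of the right side over all $\ell$-sites is $8/n$. Multiply by $q^\ell/(2\ell)$ and sum over $\ell$.
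\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonbip}]
For any regular graph $G$, the quantity $\lambda(G)$ is the maximum of $|v^\top A_Gv|$ over unit vectors $v$ orthogonal to the all-ones vector. Choose a maximizer $\bm v$ for $\bH$, as a function of $\bH$. Under the coupling of Proposition~\ref{prop:coupling}, w.h.p.
\[
\lambda(\bG)\ \ge\ |\bm v^\top(A_{\bH}+\bm\Delta)\bm v|\ \ge\ \lambda(\bH)-|\bm v^\top\bm\Delta\bm v| .
\]
Fix $\delta>0$. By Lemma~\ref{lem:quiet}, Markov's inequality and~\eqref{eq:mu},
\[
\Pr\bigl[|\bm v^\top\bm\Delta\bm v|>\delta n^{-2/3}\bigr]\le\frac{8\mu}{\delta n^{1/3}}=o(1).
\]
Combining these two estimates with~\eqref{eq:edge} gives
\[
\Pr[\lambda(\bH)\le\rho]\ \ge\ \Pr\bigl[\lambda(\bG)\le\rho-\delta n^{-2/3}\bigr]-o(1)\ \ge\ 2F_1(-c_d\delta)-1-o(1).
\]
Letting $n\to\infty$ and then $\delta\to0$ gives the lower bound $2F_1(0)-1>0.66$. For the last assertion of the theorem, take $g=\lfloor\frac13\log_qn\rfloor$.
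\end{proof}

\section{Planting Two Distant Vertices}\label{sec:diam}

We prove Theorem~\ref{thm:diam} by repeating one operation, which multiplies the number of vertices by about $q$ and increases a distance by at least $2$.

\subsection{Equitable Extensions}

\begin{definition}
A \emph{two-rooted graph} $(H,x,y)$ is a connected bipartite graph in which $x$ and $y$ lie on opposite sides and have degree $d-1$, and all other vertices have degree $d$.

For $r\in\{d-1,d\}$, an \emph{$r$-extension} $(H',x',y')$ of it is formed as follows. Take an $r$-lift of $H$ whose new eigenvalues are at most $\rho$, which exists by Theorem~\ref{thm:HPS}. Add a vertex $x'$ adjacent to the whole fiber of $x$, and a vertex $y'$ adjacent to the whole fiber of $y$.
\end{definition}

\noindent The graph $H'$ is bipartite, with $x'$ and $y'$ on opposite sides. It is connected, because every component of the lift meets the fiber of $x$. It is two-rooted if $r=d-1$, and $d$-regular if $r=d$. The interior of a path from $x'$ to $y'$ projects to a walk from $x$ to $y$. Hence
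\begin{equation}\label{eq:extension}
|V(H')|=r|V(H)|+2,\qquad \dist_{H'}(x',y')\ge\dist_H(x,y)+2 .
\end{equation}

For a graph $H$ with two distinguished vertices $x,y$, and for $t\ge0$, define
\[
M_t(H)=\rho I-A_H-t\,(e_xe_x^\top+e_ye_y^\top).
\]

\begin{lemma}\label{lem:extension}
Let $H'$ be an $r$-extension of $H$ and let $0\le t<\rho$. Then $M_t(H')$ and $M_{r/(\rho-t)}(H)$ have the same number of negative eigenvalues.
\end{lemma}

\begin{proof}
The fibers, together with $\{x'\}$ and $\{y'\}$, form an equitable partition of $H'$. So the space $U$ of functions that are constant on each cell is invariant under $M_t(H')$, and so is $U^\perp$.

A function in $U^\perp$ vanishes at $x'$ and $y'$ and sums to zero on each fiber. The added edges and the term involving $t$ therefore act as zero on it. The eigenvalues of $M_t(H')$ on $U^\perp$ are thus $\rho$ minus the new eigenvalues of the lift, and they are nonnegative.

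On $U$ we use the orthonormal basis of normalized indicators of cells. Let $P$ be the matrix with columns $e_x$ and $e_y$. In this basis the restriction of $M_t(H')$ is
\[
\begin{pmatrix}\rho I-A_H&-\sqrt r\,P\\-\sqrt r\,P^\top&(\rho-t)I_2\end{pmatrix}.
\]
The lower right block is positive definite, and its Schur complement is $M_{r/(\rho-t)}(H)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:diam}}

Let $H_0$ be $K_{d,d}$ with one edge $xy$ removed. It is two-rooted, and $\dist_{H_0}(x,y)=3$. Fix $R\ge1$. For $0\le i<R$ let $H_{i+1}$ be a $q$-extension of $H_i$, and let $G$ be a $d$-extension of $H_R$. Then $G$ is $d$-regular and bipartite.

We first show that $M_{\sqrt q}(H_0)$ has at most one negative eigenvalue. It equals $\rho I-A_{K_{d,d}}-W$, where $W$ is supported on the coordinates $x,y$ and is given there by
\[
\begin{pmatrix}\sqrt q&-1\\-1&\sqrt q\end{pmatrix}.
\]
The norm of $W$ is $\sqrt q+1\le\rho$, and $A_{K_{d,d}}$ is negative semidefinite on the orthogonal complement of the all-ones vector. So $M_{\sqrt q}(H_0)$ is positive semidefinite on a hyperplane, as required.

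The value $t=\sqrt q$ is a fixed point of $t\mapsto q/(\rho-t)$. By Lemma~\ref{lem:extension} and induction, $M_{\sqrt q}(H_R)$ has at most one negative eigenvalue. Since $d\le2q$, we have $d/\rho\le\sqrt q$, and so $M_{d/\rho}(H_R)\succeq M_{\sqrt q}(H_R)$. Applying Lemma~\ref{lem:extension} with $r=d$ and $t=0$ shows that $\rho I-A_G$ has at most one negative eigenvalue. Hence $\lambda_2(G)\le\rho$, and $G$ is a bipartite Ramanujan graph.

It remains to compare its size and its diameter. By~\eqref{eq:extension} and $q\ge2$, we have $|V(H_{i+1})|+2\le q\,(|V(H_i)|+2)$. The number of vertices of $G$ therefore satisfies
\[
q^R\le N\le2d(d+1)\,q^R\le q^{R+5}.
\]
Again by~\eqref{eq:extension}, the last two vertices added are at distance at least
\[
3+2(R+1)=2R+5\ \ge\ 2\log_qN-5 .
\]
As $R$ is arbitrary, the theorem follows. \qed

\end{document}
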